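\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\Eff}{\operatorname{Eff}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\con}{\mathrm{con}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Partition Functions of Local Calabi-Yau Threefolds]{Convergence and Reconstruction of Gromov-Witten Partition Functions of Local Calabi-Yau Threefolds}
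\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a crepant resolution of an isolated threefold singularity whose exceptional locus is a union of smooth surfaces and supports an anti-ample divisor.
No torus action is assumed.
We prove that its all-genus Gromov-Witten partition function has a positive radius of convergence for every real string coupling outside a set of Hausdorff dimension zero, and that its BPS indices of degree $d$ are at most $\exp(O(d\log d))$.
The main tool is a linear recursion attached to any smooth rational or ruled surface in a Calabi-Yau threefold.
The recursion also computes the invariants of the resolution in all genera from the exceptional surfaces and their intersection numbers.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Gromov-Witten theory of toric Calabi-Yau threefolds is known in all genera.
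It is computed by the topological vertex \cite{AKMV,LLLZ,MNOP,MOOP} and by the topological recursion on the mirror curve \cite{FLZ}.
Much less is known for resolutions of non-toric singularities, which appear throughout the classification of five-dimensional superconformal field theories \cite{JKKV}.
Diaconescu and Florea \cite{DF} and Konishi and Minabe \cite{KM} applied vertex methods to non-toric del Pezzo surfaces.
Katz and Nam \cite{KN} studied local invariants of reducible surfaces.
In general, the invariants are expected to be determined by classical data through conjectural blowup equations \cite{KKKL}.

Convergence in Gromov-Witten theory has mostly been studied at a fixed genus \cite{CI,Iritani07,Iritani26}.
It is a different problem to fix the string coupling, sum over all genera in each degree, and ask whether the resulting series in the Novikov variables converges.
Series of this kind, at real coupling, enter the non-perturbative topological string of Grassi, Hatsuda and Mari\~no \cite{GHM}.
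Convergence theorems are available for Nekrasov functions, which are explicit sums over partitions \cite{FM,LeFloch}, and the question has been examined numerically for some compact threefolds \cite{AKP}.
It is tied to the growth of BPS indices.
On a compact Calabi-Yau threefold, black hole entropy predicts growth of order $\exp(cd^{3/2})$ in the degree $d$ \cite{KKV}.
On a local threefold gravity is decoupled, and such growth should not occur.

We prove convergence, and exclude this growth, for local threefolds with smooth exceptional divisors.

\begin{theorem}[Theorem \ref{thm:convergence}, Theorem \ref{thm:growth}]
\label{thm:main1}
Consider a crepant resolution of an isolated threefold singularity.
Suppose that its exceptional locus is a union of smooth surfaces and supports an anti-ample divisor.

{\rm (1)}
The partition function converges near the large radius limit for every $q$ such that $|q|=1$ and $\inf_{n\geq1}|1-q^n|^{1/n}>0$.

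{\rm (2)}
There is a constant $c$ such that all BPS indices of degree $d$ have absolute value at most $(2d)^{cd}$.
\end{theorem}

The objects in Theorem \ref{thm:main1} are as follows.
Let $N_{g,\beta}$ be the genus $g$ invariant of a class $\beta$ of exceptional curves.
The \emph{partition function} is
\[
Z=\sum_\beta Z_\beta Q^\beta=\exp\biggl(\sum_{\beta\neq0}\sum_{g\geq0}N_{g,\beta}u^{2g-2}Q^\beta\biggr).
\]
Each $Z_\beta$ is a rational function of $q=e^{iu}$, where $u$ is the string coupling.
Part (1) says that $\sum_\beta|Z_\beta(q)|\epsilon^{\deg\beta}$ is finite for some $\epsilon>0$.
Some arithmetic condition on $q$ is needed, because the $Z_\beta$ have poles at roots of unity.
Our condition fails only if $u/2\pi$ is rational or a Liouville number.
The \emph{BPS indices} are the coefficients of the Laurent polynomial
\[
\Omega_\beta(q)=\sum_{g\geq0}n_{g,\beta}(2-q-q^{-1})^g
\]
formed from the Gopakumar-Vafa invariants $n_{g,\beta}$.
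The number of exceptional surfaces is arbitrary, and they need not meet transversally.

Since no explicit formula for $Z$ is available in this generality, we first construct a recursion.
It holds on any projective threefold, and the surface in it need not be contractible.

\begin{theorem}[Theorem \ref{thm:recursion}, Proposition \ref{prop:kernel}]
\label{thm:main2}
Let $E$ be a smooth projective surface of Kodaira dimension $-\infty$.
There are explicit functions $r_{n,\gamma}\in\Q(q)$, indexed by integers $n<0$ and non-zero effective classes $\gamma$ on $E$, with the following property.
If $X\supset E$ is a smooth projective threefold with $K_X|_E$ numerically trivial, then
\[
Z_\beta=\sum_{\gamma}r_{E\cdot\beta,\gamma}\,Z_{\beta-\gamma}
\]
for every class $\beta$ with $K_X\cdot\beta=0$ and $E\cdot\beta<0$.
For $q$ as in Theorem \ref{thm:main1}, the numbers $r_{n,\gamma}(q)$ grow at most exponentially in $\gamma$, uniformly in $n$.
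\end{theorem}

In the situation of Theorem \ref{thm:main1}, every non-zero effective class of exceptional curves is negative on some exceptional surface.
Hence the recursion closes.

\begin{corollary}[Corollary \ref{cor:reconstruction}]
In the situation of Theorem \ref{thm:main1}, the invariants $N_{g,\beta}$ are determined by the exceptional surfaces $E_i$, the maps from $H_2(E_i)$ to the lattice of curve classes, and the intersection numbers with the $E_i$.
\end{corollary}

\begin{remark}
Several ingredients have precedents.
We start from the degeneration to the normal cone of $E$, whose systematic use is due to Maulik and Pandharipande \cite{MP}.
The resulting expansion of $Z$ (Proposition \ref{prop:expansion}) corresponds to the Wilson loop expansion in physics \cite{HKKW,KKK}.
For rational $E$ we pass to a toric deformation, as Konishi and Minabe \cite{KM} did for surfaces with nef anti-canonical class.
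For irrational $E$ the recursion is a form of the Weyl symmetry of ruled surfaces \cite{BM,KMP,Wilson}.
The new step is a change of basis.
We show that the Wilson loop series can be replaced by vertex sums with a one-row partition on a single outer leg, with no positivity assumption on $E$.
These sums satisfy estimates that are independent of the length of the row, and this uniformity survives the triangular inversion that defines $r_{n,\gamma}$.
\end{remark}

\begin{remark}
Our results have two limitations.
Singular exceptional divisors are not covered.
Also, while we prove an exponential bound for $\Omega_\beta(q)$ at every $q$ as in Theorem \ref{thm:main1} (1), the bound for its coefficients has an extra factor $\log d$ in the exponent.
We expect that this factor can be removed, but we do not prove it.
\end{remark}

Section 2 collects the known results that we use, namely the Gopakumar-Vafa formula, the degeneration formula, flop invariance and the topological vertex.
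In Section 3 we expand the partition function along a surface.
In Section 4 we make the expansion explicit, first for rational and then for irrational ruled surfaces, and obtain the recursion.
Section 5 contains the estimates, the proof of Theorem \ref{thm:main1} and examples.

\section{Gromov-Witten Theory of Threefolds}

This section fixes notation and recalls results from the literature.
All varieties are defined over $\C$.
Curve classes are taken in integral homology modulo torsion, and $\Eff(-)$ denotes the semigroup of effective classes, including $0$.
We put $\Bbbk=\C(\!(u)\!)$ and $q=e^{iu}$.

\subsection{Partition Function and BPS Indices}

Let $X$ be a smooth projective threefold.
For $\beta\neq0$ with $K_X\cdot\beta=0$, let $N_{g,\beta}$ be the degree of the virtual class of $\overline{\mathcal M}_g(X,\beta)$.
We set
\[
F=\sum_{\beta\neq0}F_\beta Q^\beta=\sum_{\beta\neq0}\sum_{g\geq0}N_{g,\beta}u^{2g-2}Q^\beta,
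\qquad
Z(X)=\sum_\beta Z_\beta Q^\beta=\exp F,
\]
where the sums run over classes with $K_X\cdot\beta=0$.
The series $Z_\beta\in\Bbbk$ counts stable maps with possibly disconnected domain and no contracted connected component.
The same convention applies to all series denoted by $Z$ below.

\begin{theorem}[\cite{IP,DIW}]
\label{thm:GV}
There are Laurent polynomials $\Omega_\beta=\sum_m\Omega(\beta,m)q^m\in\Z[q,q^{-1}]$ such that
\[
F=\sum_{\beta\neq0}\sum_{k\geq1}\frac{\Omega_\beta(q^k)}{k\,(2-q^k-q^{-k})}\,Q^{k\beta}.
\]
\end{theorem}

In particular $F_\beta$ and $Z_\beta$ are rational functions of $q$, whose poles in $\C^\times$ lie at roots of unity.
M\"obius inversion gives
\begin{equation}
\label{eq:mobius}
\Omega_\beta(q)=(2-q-q^{-1})\sum_{k\mid\beta}\frac{\text{\rm M\"ob}(k)}{k}F_{\beta/k}(q^k).
\end{equation}

\subsection{Degeneration and Flops}
\label{subsect:degeneration}

Let $E\subset X$ be a smooth connected surface with normal bundle $N$, and let $P=\PP(N\oplus\cO)$ be the projective completion of $N$.
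We write $E_0$ for the zero section, $E_\infty$ for the section at infinity and $h$ for the class of a fiber.
A class $\gamma\in H_2(E)$ is regarded as a class on $X$ by the inclusion, and as a class on $P$ by the zero section.

Fix a homogeneous basis of $H^*(E)$ that contains the point class.
A \emph{weighted partition} $\eta$ is a partition whose parts are labeled by basis elements.
We write $\ell(\eta)$ for its length and $\eta^\vee$ for the partition with dual labels.
The degeneration formula \cite{Li,LR} reads
\begin{equation}
\label{eq:degeneration}
Z_\beta(X)=\sum_{\beta'+\gamma=\beta}\ \sum_{\eta}\mathfrak z(\eta)\,u^{2\ell(\eta)}\,
Z_{\beta'}(X/E\mid\eta^\vee)\,Z_{\gamma+kh}(P/E_\infty\mid\eta).
\end{equation}
Here $\beta'\in\Eff(X)$, $\gamma\in\Eff(E)$ and $k=E\cdot\beta'\geq0$.
The weighted partition $\eta$ has size $k$, and $\mathfrak z(\eta)$ is a combinatorial constant.
We need two standard variants of \eqref{eq:degeneration}; see \cite{BP,MP,MOOP}.
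\begin{itemize}
\item[(a)] One may insert point classes on the left-hand side. They then appear in the factor for $X/E$.
\item[(b)] The formula holds equivariantly for a quasi-projective $X$ with an action of a torus $T$ that preserves the projective surface $E$, if the fixed loci in the moduli spaces are proper. The invariants of $X$ and $X/E$ are then defined by localization, and the basis of $H^*(E)$ is replaced by homogeneous equivariant lifts.
\end{itemize}

A \emph{$(-1,-1)$-curve} is a smooth rational curve with normal bundle $\cO(-1)^{\oplus2}$.
By \cite{FP}, the covers of such a curve of class $e$ contribute to $Z$ the factor
\begin{equation}
\label{eq:conifold}
Z_{\con}(Q^e)=\exp\sum_{k\geq1}\frac{Q^{ke}}{k\,(2-q^k-q^{-k})}.
\end{equation}

\begin{theorem}[{\cite[Theorem A]{LR}}]
\label{thm:flop}
Suppose that two smooth projective threefolds are related by a flop of $(-1,-1)$-curves.
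Under the induced identification of curve classes, their connected invariants with point insertions agree in all genera, for every class outside the span of the flopped curves.
\end{theorem}

\subsection{Topological Vertex}
\label{subsect:vertex}

For a partition $\mu$, let $\mu^t$ be its transpose and put $\kappa(\mu)=\sum_i\mu_i(\mu_i-2i+1)$.
We denote by $q^{\mu+\rho}$ the specialization of symmetric functions whose power sums are
\begin{equation}
\label{eq:powersum}
p_n(q^{\mu+\rho})=\frac{1}{q^{n/2}-q^{-n/2}}+\sum_i(q^{n\mu_i}-1)\,q^{n(1/2-i)}.
\end{equation}
In terms of skew Schur functions, we define
\[
\pair{\lambda}{\nu}_\mu=\sum_\eta s_{\lambda/\eta}(q^{\mu^t+\rho})\,s_{\nu/\eta}(q^{\mu+\rho}),
\qquad
C_{\lambda\mu\nu}=q^{\kappa(\nu)/2}s_\mu(q^\rho)\pair{\lambda}{\nu^t}_\mu .
\]

Let $Y$ be a smooth quasi-projective toric Calabi-Yau threefold.
We define $Z(Y)$ by localization with respect to the two-dimensional torus $T$ that preserves the volume form.
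By \cite{LLLZ,MNOP,MOOP}, $Z(Y)$ is a sum over all assignments of partitions to the compact invariant curves.
Each fixed point contributes a factor $C_{\lambda\mu\nu}$.
A curve of class $e$ with normal bundle $\cO(n-1)\oplus\cO(-n-1)$ and partition $\lambda$ contributes $(-1)^{(n+1)|\lambda|}q^{n\kappa(\lambda)/2}Q^{|\lambda|e}$.
An orientation of the curve fixes the sign of $n$ and the end at which $\lambda$ is transposed.
We use the form of this rule given in \cite{Konishi,ORV}.

We apply it to the following threefolds.
Let $S$ be a smooth projective toric surface.
We call $S$ \emph{normalized} if its fan contains the cone spanned by $(1,0)$ and $(0,1)$, and all other rays lie in the closed negative quadrant.
The fan of the total space of $K_S$ is the cone over a triangulated polygon.
For $a\in\Z$, we attach to this polygon the triangle with vertices $(1,0)$, $(0,1)$, $(1+a,1-a)$, and denote the resulting smooth toric Calabi-Yau threefold by $Y_a$.
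The line $x+y=1$ separates the new triangle from the polygon.
Therefore $Y_a$ is quasi-projective, as one sees by giving the new vertex a large height.

The threefold $Y_a$ has one compact invariant curve $\Gamma$ outside $S$.
It has normal bundle $\cO(a-1)\oplus\cO(-a-1)$ and satisfies $S\cdot\Gamma=1$.
Its class is independent of $H_2(S)$, since $\Gamma$ meets the new toric divisor and $S$ does not.
Let $D_1,\dots,D_M$ be the invariant curves of $S$ in cyclic order, with $\Gamma\cap S=D_M\cap D_1$, and put $d_j=D_j^2$.
Define
\begin{equation}
\label{eq:W}
W_\mu=\sum_{\lambda^1,\dots,\lambda^M}
\pair{\lambda^M}{\lambda^1}_\mu\prod_{j=1}^{M-1}\pair{\lambda^j}{\lambda^{j+1}}_\emptyset
\prod_{j=1}^M(-1)^{d_j|\lambda^j|}q^{-(d_j+2)\kappa(\lambda^j)/2}Q^{|\lambda^j|D_j}.
\end{equation}
This is an element of $\Q(q)[\![\Eff(S)]\!]$ with constant term $1$.
The vertex rule gives
\begin{equation}
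\label{eq:ZYa}
Z(Y_a)=\sum_\mu(-1)^{(a+1)|\mu|}q^{\pm a\kappa(\mu)/2}s_\mu(q^\rho)s_{\mu^t}(q^\rho)\,W_\mu\,Q^{|\mu|\Gamma},
\end{equation}
where the sign $\pm$ depends only on the choice of the cyclic order.

\section{Expansion along a Surface}

Throughout this section, $E\subset X$ is a smooth connected projective surface such that $K_X|_E$ is numerically trivial.
Then $N$ is numerically equivalent to $K_E$, so that $E\cdot\gamma=K_E\cdot\gamma$ for $\gamma\in H_2(E)$.

\subsection{Invariants of the Projective Completion}

Let $\eta_k$ be the weighted partition with $k$ parts equal to $1$, all labeled by the point class.

\begin{lemma}
\label{lem:cap}
The series $Z_{\gamma+kh}(P/E_\infty\mid\eta)$ vanishes unless $\eta=\eta_k$.
The same holds equivariantly, and for $\eta=\eta_k$ the equivariant series equals the non-equivariant one.
\end{lemma}

\begin{proof}
We have $c_1(P)=E_0+E_\infty-K_E$.
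Hence $c_1(P)\cdot\gamma=0$ and $c_1(P)\cdot h=2$.
The moduli space of relative maps with $\ell=\ell(\eta)$ contact points therefore has virtual dimension $2k-(k-\ell)=k+\ell$ in every genus.
The labels of $\eta$ have total complex degree at most $2\ell\leq k+\ell$, and this degree equals $k+\ell$ only for $\eta=\eta_k$.
Since the moduli space is proper, an equivariant integral is a polynomial in the equivariant parameters.
It vanishes if its degree is negative, and it equals the non-equivariant integral if its degree is zero.
\end{proof}

The series $Z_{kh}(P/E_\infty\mid\eta_k)$ is not zero, because its term of lowest order in $u$ counts the union of the fibers through $k$ given points.
We define
\[
\Psi_k=\sum_{\gamma\in\Eff(E)}\frac{Z_{\gamma+kh}(P/E_\infty\mid\eta_k)}{Z_{kh}(P/E_\infty\mid\eta_k)}\,Q^\gamma\ \in\Bbbk[\![\Eff(E)]\!]
\qquad(k\geq0).
\]
These series are unchanged under deformations of the pair $(E,N)$.
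Formula \eqref{eq:degeneration} and Lemma \ref{lem:cap} give the following.

\begin{proposition}
\label{prop:expansion}
There exist $c_{\beta'}\in\Bbbk$ such that
\begin{equation}
\label{eq:expansion}
Z(X)=\sum_{\beta'\in\Eff(X),\ E\cdot\beta'\geq0}c_{\beta'}\,Q^{\beta'}\,\Psi_{E\cdot\beta'}.
\end{equation}
An expansion with the same $\Psi_k$ holds in the variants {\rm (a)} and {\rm (b)} of Section \ref{subsect:degeneration}.
In {\rm (b)} the $c_{\beta'}$ may depend on the equivariant parameters.
\end{proposition}

\subsection{Reduced Series}

Only the span of the series $\Psi_k$ matters in \eqref{eq:expansion}.
We now describe the freedom that this leaves.

\begin{definition}
A \emph{unital family} is a sequence $\Phi=(\Phi_k)_{k\geq0}$ of series $\Phi_k=\sum_\gamma\Phi_{k,\gamma}Q^\gamma$ in $\Bbbk[\![\Eff(E)]\!]$ with $\Phi_{k,0}=1$.
For $k\geq0$, we denote by $V_k(\Phi)$ the space of all sums
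\[
\sum_{\gamma\in\Eff(E),\ k+K_E\cdot\gamma\geq0}c_\gamma\,Q^\gamma\,\Phi_{k+K_E\cdot\gamma}\qquad(c_\gamma\in\Bbbk).
\]
The \emph{free coefficients} of an element of $V_k(\Phi)$ are its coefficients of $Q^\gamma$ with $k+K_E\cdot\gamma\geq0$.
\end{definition}

The passage from $(c_\gamma)$ to the free coefficients is unitriangular with respect to any ample degree.
Hence an element of $V_k(\Phi)$ is determined by its free coefficients, and these can be prescribed arbitrarily.
We let $R_k\in V_k(\Psi)$ be the element with constant term $1$ whose other free coefficients vanish:
\[
R_k=1+\sum_{k+K_E\cdot\gamma<0}R_{k,\gamma}Q^\gamma .
\]

\begin{lemma}
\label{lem:basis}
Let $\Phi$ be a unital family with $\Phi_k\in V_k(\Psi)$ for all $k$.

{\rm (1)}
We have $V_k(\Phi)=V_k(\Psi)$, and $Z(X)$ has an expansion \eqref{eq:expansion} with $\Phi$ in place of $\Psi$.

{\rm (2)}
For $k+K_E\cdot\gamma<0$, we have
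\begin{equation}
\label{eq:R}
R_{k,\gamma}=\sum_{m\geq1}(-1)^{m-1}\sum_{\gamma_1+\dots+\gamma_m=\gamma}\ \prod_{j=1}^m\Phi_{k_{j-1},\gamma_j}.
\end{equation}
Here $k_j=k+K_E\cdot(\gamma_1+\dots+\gamma_j)$, and the inner sum runs over sequences of non-zero effective classes with $k_0,\dots,k_{m-1}\geq0$.
\end{lemma}

\begin{proof}
By definition, $Q^\gamma V_{k+K_E\cdot\gamma}(\Psi)\subset V_k(\Psi)$ whenever $k+K_E\cdot\gamma\geq0$.
This gives $V_k(\Phi)\subset V_k(\Psi)$.
Equality follows because both spaces are parametrized by the free coefficients.
In particular $\Psi_k\in V_k(\Phi)$, and substitution in \eqref{eq:expansion} proves (1).

For (2), we claim that
\[
R_k=\Phi_k-\sum_{\gamma\neq0,\ k+K_E\cdot\gamma\geq0}\Phi_{k,\gamma}\,Q^\gamma R_{k+K_E\cdot\gamma}.
\]
Indeed, both sides belong to $V_k(\Psi)$ and have the same free coefficients.
Iteration of this identity gives \eqref{eq:R}.
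\end{proof}

Taking $\Phi=\Psi$ in \eqref{eq:R}, we see that the $R_{k,\gamma}$ are deformation invariants of $(E,N)$.

\begin{corollary}
\label{cor:R}
If $K_X\cdot\beta=0$ and $E\cdot\beta<0$, then
\[
Z_\beta=\sum_{\gamma\in\Eff(E),\ E\cdot(\beta-\gamma)\geq0}R_{E\cdot(\beta-\gamma),\gamma}\,Z_{\beta-\gamma}.
\]
\end{corollary}

\begin{proof}
By Lemma \ref{lem:basis} (1), we can write $Z(X)=\sum c_{\beta'}Q^{\beta'}R_{E\cdot\beta'}$.
In the series $Q^{\beta'}R_{E\cdot\beta'}$, the class $\beta'$ is the only one that is non-negative on $E$.
Hence $c_{\beta'}=Z_{\beta'}$.
It remains to take the coefficient of $Q^\beta$.
\end{proof}

\section{Formal Reconstruction of $Z$}

From now on $E$ has Kodaira dimension $-\infty$.
Its N\'eron-Severi group is torsion free, so $N$ can be deformed to $K_E$.
We may thus take $N=K_E$ when we compute invariants of $P$.

\subsection{Rational Surfaces}
\label{subsect:rational}

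A smooth projective rational surface is deformation equivalent to $\PP^1\times\PP^1$ or to a blowup of $\PP^2$ at finitely many points.
Each deformation class contains a normalized toric surface.
For $\PP^2$ and $\PP^1\times\PP^1$ we take the usual fans.
For the blowups we add the ray $(0,-1)$ to the fan of $\PP^2$, and then repeatedly subdivide the cone between $(-1,-1)$ and $(0,-1)$.
It therefore suffices to compute $R_{k,\gamma}$ for a normalized toric surface $S$.

\begin{proposition}
\label{prop:toric}
For a normalized toric surface $S$ and every $k\geq0$, the series $W_{(k)}$ of the one-row partition $(k)$ belongs to $V_k(\Psi)$.
\end{proposition}

\begin{proof}
We apply variant (b) of Proposition \ref{prop:expansion} to $S\subset Y_a$.
The fixed loci are proper, since every compact $T$-invariant curve lies in $S\cup\Gamma$.
The classes that occur are $\beta'=k\Gamma+\gamma$ with $\gamma\in\Eff(S)$, and they satisfy $S\cdot\beta'=k+K_S\cdot\gamma$.
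Hence the coefficient of $Q^{k\Gamma}$ in $Z(Y_a)$ belongs to $V_k(\Psi)$ after an extension of scalars.
By \eqref{eq:ZYa} its free coefficients lie in $\Bbbk$, so no extension is needed.
Thus
\[
\sum_{|\mu|=k}q^{a\kappa(\mu)/2}s_\mu(q^\rho)s_{\mu^t}(q^\rho)\,W_\mu\in V_k(\Psi)\qquad\text{for all }a\in\Z.
\]
Distinct values of $\kappa$ give distinct elements $q^{\kappa/2}$ of $\Bbbk$.
By the Vandermonde determinant, the partial sum over the partitions with a given value of $\kappa$ also belongs to $V_k(\Psi)$.
Among the partitions of $k$, the maximum of $\kappa$ is attained only at $\mu=(k)$.
Since $s_\mu(q^\rho)s_{\mu^t}(q^\rho)\neq0$ by the hook formula, the assertion follows.
\end{proof}

Consequently, for every rational surface $E$, the coefficients $R_{k,\gamma}$ are given by \eqref{eq:R} computed on $S$ with $\Phi_k=W_{(k)}$.
In particular they belong to $\Q(q)$.

\begin{remark}
\label{rem:support}
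In general $-K_S$ is not nef and curves in $Y_a$ move in non-compact families.
This does no harm, because Lemma \ref{lem:cap} uses only the properness of $P$.
Note also that $W_{(k)}$ may involve classes that are effective on $S$ but not on $E$.
They cancel in \eqref{eq:R}, since $R_k$ is supported on $\Eff(E)$ by its definition.
\end{remark}

\subsection{Irrational Ruled Surfaces}

Let $E\to C$ be a surface ruled over a curve of genus $g\geq1$, not necessarily minimal.
Let $f$ be the class of a general fiber.
We consider the reflection
\[
\sigma(\beta)=\beta+(E\cdot\beta)f
\]
on curve classes of $X$, and the reflection on curve classes of $P$ defined by the same formula with $E_0$ in place of $E$.
Let $A_k\in\Bbbk[\![\Eff(E)]\!]$ be the series whose coefficient of $Q^\gamma$ is the disconnected absolute invariant of $P$ in class $\gamma+kh$ with $k$ point insertions.
Its constant term is non-zero, for the same reason as before.
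Variant (a) of Proposition \ref{prop:expansion}, applied to $E_0\subset P$, shows that
\begin{equation}
\label{eq:AinV}
A_k\in V_k(\Psi).
\end{equation}

\begin{proposition}
\label{prop:Weyl}
There is a finite product $Z_{\fib}=\prod_jZ_{\con}(Q^{e_j})$, with non-zero $e_j\in\Eff(E)$, such that $Q^{kh}A_k/Z_{\fib}$ is invariant under $\sigma$ for all $k\geq0$.
\end{proposition}

\begin{proof}
We first assume that $E$ is the blowup of a $\PP^1$-bundle at points in distinct fibers.
Choose $t\in H^1(E,K_E)\cong H^0(C,K_C)$ with simple zeros that avoid the singular fibers.
Let $0\to K_E\to\mathcal V\to\cO\to0$ be the extension with class $t$.
The bundle $P_t$ of lines in $\mathcal V$ is a deformation of $P$.
It contains the section $E_\infty=\PP(K_E)$, and $U=P_t\setminus E_\infty$ is the $K_E$-torsor with class $t$.

We describe $U$ over a small disc in $C$ with coordinate $z$.
There $E$ is the product of the disc with $\PP^1$, or the blowup of this product at $(z,x)=(0,0)$, where $x$ is a coordinate on $\PP^1$.
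We put $\varepsilon=0$ in the first case and $\varepsilon=1$ in the second.
Let $\Sigma_0$ and $\Sigma_\infty$ be the strict transforms of $\{x=0\}$ and $\{x=\infty\}$.
The form $dz\wedge dx/x$ identifies $K_E$ with $\cO(-\Sigma_0-\Sigma_\infty)$.
The Koszul extension
\[
0\to K_E\to\cO(-\Sigma_0)\oplus\cO(-\Sigma_\infty)\to\cO\to0
\]
generates the first direct image of $K_E$, so $t$ is $\tau(z)$ times its class for a holomorphic function $\tau$.
Let $v_0$ and $v_\infty$ be the functions on the total space of the middle term given by the inclusions of the two summands in $\cO$.
Then $U$ is the hypersurface $v_0-v_\infty=\tau(z)$.
The functions $y=xv_\infty$ and $y'=z^\varepsilon v_0/x$ are regular.
They exhibit the total space as the standard small resolution of $yy'=z^\varepsilon v_0v_\infty$.
Hence $U$ is a small resolution of
\begin{equation}
\label{eq:quadric}
yy'=z^\varepsilon v_0v_\infty,\qquad v_0-v_\infty=\tau(z).
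\end{equation}
This threefold has one node over each zero of $t$, two nodes over each point with a singular fiber, and no other singularities.
Thus the compact curves in $U$ that are contracted in $C$ are finitely many disjoint $(-1,-1)$-curves.
Let $e_j$ be their classes.

The threefold \eqref{eq:quadric} has the involution
\[
(y,y',v_0,v_\infty)\mapsto(-y,-y',-v_\infty,-v_0).
\]
A general fiber of $P_t\to C$ is $\PP^1\times\PP^1$, with $E_\infty$ as the diagonal.
On this fiber the involution is the unique automorphism that exchanges the rulings and fixes the diagonal pointwise.
The local involutions therefore glue to a birational involution $\iota$ of $P_t$ over $C$, which is an isomorphism in codimension one.

The divisor $-K_{P_t}=2E_\infty$ is nef and big over $C$.
The curves in fibers on which it has degree zero are exactly the $(-1,-1)$-curves found above.
Hence $\iota$ descends to an automorphism of the contraction of these curves, and it is a composition of flops of them and an isomorphism \cite{Kollar}.
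It is an isomorphism near $E_\infty$ and fixes all curve classes that come from $E_\infty$.
It sends $h$ to the class $h+f$ of the other ruling.
These classes span $H_2(P_t)$, so $\iota_*=\sigma$.

The series $\sum_kQ^{kh}A_k/k!$ is the exponential of the generating series of connected invariants of $P_t$ with point insertions.
By \eqref{eq:conifold}, the classes in the span of the $e_j$ contribute the factor $Z_{\fib}$.
By Theorem \ref{thm:flop}, the sum over the other classes is invariant under $\sigma$.
This proves the assertion for our special $E$.

An arbitrary $E$ is deformation equivalent to such a surface, and the series $A_k$ do not change under the deformation.
The genus-zero invariants of $P$ in the classes $e_j$ are positive, so these classes are effective on the original surface as well.
\end{proof}

\begin{corollary}
\label{cor:Weyl}
The series $Z(X)/Z_{\fib}$ is invariant under $\sigma$.
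\end{corollary}

\begin{proof}
By \eqref{eq:AinV} and Lemma \ref{lem:basis} (1), we can write $Z(X)=\sum c_{\beta'}Q^{\beta'}A_{E\cdot\beta'}$.
Put $k=E\cdot\beta'$.
The reflection adds the same class $(k+K_E\cdot\gamma)f$ to $\beta'+\gamma$ on $X$ and to $kh+\gamma$ on $P$.
Hence each term $Q^{\beta'}A_k/Z_{\fib}$ is invariant.
\end{proof}

\subsection{The Recursion}

For $n<0$ and non-zero $\gamma\in\Eff(E)$, we define $r_{n,\gamma}\in\Q(q)$ as follows.
If $E$ is rational, we put
\[
r_{n,\gamma}=
\begin{cases}
R_{n-K_E\cdot\gamma,\gamma}&\text{if }n-K_E\cdot\gamma\geq0,\\
0&\text{otherwise}.
\end{cases}
\]
If $E$ is irrational, we write $1/Z_{\fib}=\sum_\gamma b_\gamma Q^\gamma$ and put
\[
r_{n,\gamma}=b_{\gamma+nf}-b_\gamma .
\]

\begin{theorem}
\label{thm:recursion}
Let $X$ be a smooth projective threefold, and let $E\subset X$ be a smooth surface of Kodaira dimension $-\infty$ with $K_X|_E$ numerically trivial.
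If $K_X\cdot\beta=0$ and $E\cdot\beta<0$, then
\begin{equation}
\label{eq:recursion}
Z_\beta=\sum_{\gamma\in\Eff(E)\setminus\{0\}}r_{E\cdot\beta,\gamma}\,Z_{\beta-\gamma}.
\end{equation}
\end{theorem}

\begin{proof}
For rational $E$ this is Corollary \ref{cor:R}.
For irrational $E$, put $n=E\cdot\beta$.
Corollary \ref{cor:Weyl} gives
\[
\sum_\gamma b_\gamma Z_{\beta-\gamma}=\sum_\gamma b_\gamma Z_{\beta+nf-\gamma}=\sum_\gamma b_{\gamma+nf}Z_{\beta-\gamma}.
\]
Since $b_0=1$ and $b_{nf}=0$, this is \eqref{eq:recursion}.
\end{proof}

We now turn to the resolutions in Theorem \ref{thm:main1}.
We take a projective compactification of the singular threefold and resolve its singularities away from the given point.
This does not affect the moduli spaces of maps to the exceptional locus, and it puts us in the following setting.

\begin{assumption}
\label{assump:local}
The morphism $\pi\colon X\to\overline X$ is a birational morphism of projective threefolds, and $X$ is smooth.
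Its exceptional locus is a union of smooth surfaces $E_1,\dots,E_r$, each of which is mapped to a point.
Each $K_X|_{E_i}$ is numerically trivial, and $-\sum_ia_iE_i$ is $\pi$-ample for some integers $a_i>0$.
\end{assumption}

We call a class $\beta\in\Eff(X)$ \emph{exceptional} if $\pi_*\beta=0$.
The \emph{local partition function} is the part of $Z(X)$ supported on exceptional classes.
Its logarithm is the corresponding part of $F$.

\begin{corollary}
\label{cor:reconstruction}
Under Assumption \ref{assump:local}, the recursions \eqref{eq:recursion} for $E_1,\dots,E_r$ determine the local partition function from the initial value $Z_0=1$.
\end{corollary}

\begin{proof}
Put $D=\sum_ia_iE_i$.
The divisor $-a_iK_{E_i}$ is numerically equivalent to $(-D+\sum_{j\neq i}a_jE_j)|_{E_i}$, which is the sum of an ample and an effective divisor.
Hence $E_i$ has Kodaira dimension $-\infty$.
A non-zero exceptional class $\beta$ satisfies $D\cdot\beta<0$, so $E_i\cdot\beta<0$ for some $i$.
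Then \eqref{eq:recursion} expresses $Z_\beta$ in terms of exceptional classes of smaller degree.
\end{proof}

\section{Convergence of $Z$}

We estimate the vertex first, then the coefficients $r_{n,\gamma}$, and then $Z_\beta$.
For $|q|=1$ and $m\geq1$, we put
\[
B_m(q)=\max_{1\leq n\leq m}\Bigl(2+\frac1{|1-q^n|}\Bigr)^{1/n}\in(2,\infty],\qquad B(q)=\sup_mB_m(q).
\]
We call $q$ \emph{admissible} if $B(q)<\infty$.
This is the condition in Theorem \ref{thm:main1} (1).
From the definition we have
\begin{equation}
\label{eq:Bpower}
B_m(q^k)\leq B_{km}(q)^k .
\end{equation}
Since $B_m(q)>2$, any constant can be absorbed in a power of $B_m(q)$, and we do so freely.

We also keep track of the behavior at $q=0$ and $q=\infty$.
For a rational function $G$ of $q^{1/2}$, let $\ord G$ be the least $o\geq0$ such that $G=O(|q|^o+|q|^{-o})$ at both points.
This order is subadditive for products, and the order of a sum is at most the largest order of its terms.

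\subsection{Estimate for the Vertex}

\begin{lemma}
\label{lem:Schur}
Let $x$ be a specialization of symmetric functions with $|p_n(x)|\leq B^n$ for $n\leq|\lambda|$.
Then
\[
\sum_\eta|s_{\lambda/\eta}(x)|^2\leq(1+B^2)^{|\lambda|}.
\]
\end{lemma}

\begin{proof}
Put $l=|\lambda|$ and let $0\leq m\leq l$.
By the Cauchy identity, $\sum_{|\nu|=m}|s_\nu(x)|^2$ is the coefficient of $w^m$ in $\exp(\sum_n|p_n(x)|^2w^n/n)$.
Hence it is at most $B^{2m}$.
Let $c^\lambda_{\eta\nu}$ be the Littlewood-Richardson coefficients.
The sum of $(c^\lambda_{\eta\nu})^2$ over $|\eta|=l-m$ and $|\nu|=m$ is the squared norm of the restriction of an irreducible character of $\mathfrak S_l$ to $\mathfrak S_{l-m}\times\mathfrak S_m$.
It is therefore at most the index $\binom lm$ of this subgroup.
Applying the Cauchy-Schwarz inequality to $s_{\lambda/\eta}=\sum_\nu c^\lambda_{\eta\nu}s_\nu$, we obtain
\[
\sum_\eta|s_{\lambda/\eta}(x)|^2\leq\sum_{m=0}^l\binom lmB^{2m}=(1+B^2)^l. \qedhere
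\]
\end{proof}

Let $S$ be a normalized toric surface with $M$ invariant curves.
We write $|\gamma|_S$ for the degree with respect to a fixed ample line bundle, and put $\Phi_k=W_{(k)}$.

\begin{lemma}
\label{lem:vertex}
For $l\geq1$ and $|q|=1$, we have
\[
\sum_{|\gamma|_S=l}\ \sup_{k\geq0}|\Phi_{k,\gamma}(q)|\leq\bigl((M+2)(1+B_l(q)^2)\bigr)^l .
\]
Moreover $\ord\Phi_{k,\gamma}\leq c\,|\gamma|_S(k+|\gamma|_S)$ for a constant $c$ that depends only on $S$.
\end{lemma}

\begin{proof}
The finite sum in \eqref{eq:powersum} equals $(q^{nk}-1)q^{-n/2}$ for $\mu=(k)$.
For the transposed partition it telescopes to $(1-q^{-nk})q^{n/2}$.
Both expressions have absolute value at most $2$, whatever the value of $k$.
Hence every specialization that occurs in $W_{(k)}$ satisfies $|p_n|\leq B^n$ for $n\leq l$, where $B=B_l(q)$.
By Lemma \ref{lem:Schur} and the Cauchy-Schwarz inequality,
\[
|\pair{\lambda}{\nu}_{(k)}|\leq(1+B^2)^{(|\lambda|+|\nu|)/2}\qquad(k\geq0,\ |\lambda|,|\nu|\leq l).
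\]
A term of degree $l$ in \eqref{eq:W} has $1\leq\sum_j|\lambda^j|\leq l$, so its coefficient has absolute value at most $(1+B^2)^l$.
The number of $M$-tuples of partitions of total size $m\geq1$ is at most the number $M(M+1)^{m-1}$ of $M$-colored compositions of $m$.
Thus there are at most $(M+2)^l$ terms of degree $l$.
This proves the first assertion.
The second follows from $\ord p_n\leq nk$ and $|\kappa(\lambda)|\leq|\lambda|^2$.
\end{proof}

\subsection{Estimate for $r_{n,\gamma}$}

\begin{proposition}
\label{prop:kernel}
Let $E$ be a smooth projective surface of Kodaira dimension $-\infty$, and let $|\gamma|$ be the degree with respect to an ample line bundle on $E$.
There is an integer $c\geq1$ such that
\[
\sum_{|\gamma|=j}|r_{n,\gamma}(q)|\leq B_{cj}(q)^{cj},\qquad\ord r_{n,\gamma}\leq c\,|\gamma|^2
\]
for all $n<0$, $j\geq1$ and $|q|=1$.
\end{proposition}

\begin{proof}
Suppose that $E$ is rational, and choose $S$ as in Section \ref{subsect:rational}.
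An integer $l\geq1$ has $2^{l-1}$ compositions.
Hence \eqref{eq:R} and Lemma \ref{lem:vertex} give
\begin{equation}
\label{eq:Rbound}
\sum_{|\gamma|_S=l}\ \sup_k|R_{k,\gamma}(q)|\leq\bigl(2(M+2)(1+B_l(q)^2)\bigr)^l .
\end{equation}
If $R_{k,\gamma}\neq0$, then $\gamma$ is effective on both $E$ and $S$.
On the effective cone, any linear form is bounded by a multiple of an ample degree.
Thus $1\leq|\gamma|_S\leq c_0|\gamma|$ for an integer $c_0$.
Summing \eqref{eq:Rbound} over $l\leq c_0j$ proves the first inequality.

In a term of \eqref{eq:R} we have $k_m<0$.
For $i<m$ this implies
\[
0\leq k_i<-K_S\cdot(\gamma_{i+1}+\dots+\gamma_m)\leq c_1|\gamma|_S
\]
with a constant $c_1$.
By Lemma \ref{lem:vertex}, the order of the term is at most a constant times $|\gamma|_S\sum_i|\gamma_i|_S=|\gamma|_S^2$.
This proves the second inequality.

Suppose next that $E$ is irrational.
For $k\leq j$ we have $|2-q^k-q^{-k}|^{-1}\leq B_j(q)^{2k}$.
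By \eqref{eq:conifold}, the series $1/Z_{\fib}$ is majorized up to degree $j$ by $\prod_i(1-B_j(q)^2Q^{e_i})^{-1}$.
Its coefficients have order $0$.
Since $|\gamma+nf|<|\gamma|$, both inequalities follow.
\end{proof}

\subsection{Convergence of the Partition Function}

Fix an ample line bundle on $X$ and write $\deg\beta$ for the degree.
Let $H$ be a nef divisor such that $K_X$ has degree zero on every curve on which $H$ has degree zero.
We put
\[
\mathcal F=\{\beta\in\Eff(X)\mid H\cdot\beta=0\}.
\]
The number of effective classes of degree $d$ grows polynomially in $d$.
Hence a series $\sum a_\beta Q^\beta$ over a subset of $\mathcal F$ converges near the large radius limit if and only if $|a_\beta|$ is exponentially bounded in $\deg\beta$.

\begin{theorem}
\label{thm:convergence}
{\rm (1)}
Let $E_1,\dots,E_r\subset X$ be smooth surfaces of Kodaira dimension $-\infty$ on which $H$ is numerically trivial, and let $q$ be admissible.
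The series $\sum_{\beta\in\mathcal F}Z_\beta(q)Q^\beta$ converges near the large radius limit if and only if its part supported on the classes with $E_1\cdot\beta,\dots,E_r\cdot\beta\geq0$ does.

{\rm (2)}
Under Assumption \ref{assump:local}, there is an integer $c\geq1$ such that
\[
|Z_\beta(q)|\leq B_{cd}(q)^{cd},\qquad\ord Z_\beta\leq cd^2
\]
for all exceptional classes $\beta$ of degree $d\geq1$ and all $|q|=1$.
In particular, the local partition function converges for every admissible $q$.
\end{theorem}

\begin{proof}
Choose $c$ so that Proposition \ref{prop:kernel} holds for all $E_i$, with the polarizations restricted from $X$.

(1)
Only one implication needs proof.
Choose $\Lambda\geq2B(q)^c$ such that $|Z_\beta(q)|\leq\Lambda^{\deg\beta}$ for the classes $\beta\in\mathcal F$ that are non-negative on all $E_i$.
We prove this inequality for all $\beta\in\mathcal F$ by induction on $d=\deg\beta$.
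If $E_i\cdot\beta<0$, we apply Theorem \ref{thm:recursion} to $E_i$.
The classes $\beta-\gamma$ with $Z_{\beta-\gamma}\neq0$ belong to $\mathcal F$, so
\begin{equation}
\label{eq:induction}
|Z_\beta(q)|\leq\sum_{j=1}^dB_{cj}(q)^{cj}\Lambda^{d-j}\leq\Lambda^d\sum_{j=1}^d2^{-j}\leq\Lambda^d .
\end{equation}

(2)
We take for $H$ the pullback of an ample divisor on $\overline X$.
By the proof of Corollary \ref{cor:reconstruction}, the $E_i$ have Kodaira dimension $-\infty$, and $0$ is the only class in $\mathcal F$ that is non-negative on all of them.
Fix $d$.
The induction \eqref{eq:induction} up to degree $d$ works with $\Lambda=2B_{cd}(q)^c$.
This gives the first inequality with $c+1$ in place of $c$.
The second also follows by induction from \eqref{eq:recursion}, because $j^2+(d-j)^2\leq d^2$.
\end{proof}

\begin{remark}
For a compact Calabi-Yau threefold we may take $H=0$.
Part (1) then says that the classes that are negative on one of finitely many smooth rational or ruled surfaces cannot be the only cause of divergence.
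\end{remark}

\subsection{Growth of BPS Indices}

The estimates obtained so far say nothing at roots of unity of small order, although $\Omega_\beta$ is regular there.
We therefore bound $\Omega_\beta$ away from the poles of the recursion and then use the fact that it is a Laurent polynomial.
The same device, with equivariant parameters in place of $q$, appears in \cite{Iritani07} and \cite[Section 5.3]{Koto}.

\begin{theorem}
\label{thm:growth}
Under Assumption \ref{assump:local}, there is an integer $c\geq1$ with the following properties for every exceptional class $\beta$ of degree $d\geq1$.

{\rm (1)}
We have $|\Omega_\beta(q)|\leq B_{cd}(q)^{cd}$ for $|q|=1$, and $\Omega(\beta,m)=0$ for $|m|>cd^2$.

{\rm (2)}
We have $\sum_m|\Omega(\beta,m)|\leq(2d)^{cd}$.
\end{theorem}

\begin{proof}
We have
\[
F_\beta=\sum_{l\geq1}\frac{(-1)^{l-1}}l\sum_{\beta_1+\dots+\beta_l=\beta}Z_{\beta_1}\cdots Z_{\beta_l},
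\]
where the $\beta_i$ are non-zero exceptional classes.
The number of terms is at most exponential in $d$.
Hence $F_\beta$ satisfies the inequalities of Theorem \ref{thm:convergence} (2) with a larger $c$.
By \eqref{eq:Bpower}, so does $F_{\beta/k}(q^k)$ for each $k\mid\beta$.
Now (1) follows from \eqref{eq:mobius}, after enlarging $c$ again.

Put $L=cd^2$ and choose a prime $p$ with $2L+2\leq p\leq4L+4$.
Let $\zeta\neq1$ be a $p$-th root of unity.
For $1\leq n\leq cd<p$ we have $|1-\zeta^n|\geq4/p$, and thus $B_{cd}(\zeta)\leq p$.
It follows that $G(q)=(1-q)\Omega_\beta(q)$ satisfies $|G|\leq2p^{cd}$ at all $p$-th roots of unity, including $q=1$.
The exponents of $G$ lie in $[-L,L+1]$, so they are distinct modulo $p$.
By Fourier inversion on $\Z/p$, every coefficient of $G$ has absolute value at most $2p^{cd}$.
The coefficients of $\Omega_\beta$ are partial sums of those of $G$.
Therefore $\sum_m|\Omega(\beta,m)|\leq2p^{cd+2}$.
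Since $p=O(d^2)$, this proves (2) with a larger constant.
\end{proof}

\subsection{Examples}

\begin{example}
The argument of Proposition \ref{prop:toric} produces identities among vertex sums that can be tested by hand.
Let $S=\PP^2$ and let $Q$ be the variable of a line.
The space $V_3(\Psi)$ is spanned by $\Psi_3$ and $Q\Psi_0$, and $\Psi_0=W_\emptyset$.
The three partitions of $3$ have distinct values of $\kappa$, so $W_{(2,1)}$ also belongs to $V_3(\Psi)$.
Put $w=q+q^{-1}$.
Comparing the terms of degree one, we find
\[
W_{(3)}-W_{(2,1)}=-(w+1)(w-2)\,Q\,W_\emptyset,\qquad W_\emptyset=1-\frac{3}{w-2}\,Q+\cdots .
\]
A direct evaluation of \eqref{eq:W} gives $3(w+1)$ for the coefficient of $Q^2$ on the left-hand side, as this identity requires.
\end{example}

\begin{example}
Let $E$ be a del Pezzo surface and $X=\PP(K_E\oplus\cO)$.
The contraction of the zero section satisfies Assumption \ref{assump:local}, and the local partition function is $R_0$.
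Formulas \eqref{eq:W} and \eqref{eq:R} compute it in all genera.
This includes the del Pezzo surfaces of degree one and two, which have no smooth toric deformation with nef anti-canonical class.
\end{example}

\begin{example}
Consider the singularity $x_1^3+x_2^3+x_3^3+x_4^{3r}=0$.
Blowing up the singular point $r$ times gives a crepant resolution.
Its exceptional locus is a chain of $r-1$ minimal ruled surfaces over an elliptic curve, followed by a smooth cubic surface.
Since we only blow up points, this locus supports an anti-ample divisor.
For the ruled surfaces we have $Z_{\fib}=1$, so the partition function is invariant under the $r-1$ corresponding reflections.
These symmetries and the recursion for the cubic surface determine it.
By Theorem \ref{thm:convergence}, it converges for every $r$ and every admissible $q$.
\end{example}

\end{document}
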